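# Flops from smooth 4-folds which contract an irreducible surface to an isolated singular point

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X\to Y$ be a projective small resolution of an isolated Gorenstein 4-fold singularity, with irreducible exceptional locus $S$. Suppose that the flopped variety is smooth, or that the flopped locus is a curve. We prove that $S$ is a plane or a normal quadric, and we determine its analytic neighborhood. In particular, a flop of this kind between smooth 4-folds is a Mukai flop or a flop over the cone on $\mathbb P^1\times\mathbb P^1\times\mathbb P^1$. Any flop not covered by these two cases would give a counterexample to Shokurov's characterization of smooth points by minimal log discrepancies.

## Contents

- §0. Introduction.
- §1. $H^2(X,T_X)=0$ and its consequences.
- §2. The normalization of $S$.
- §3. The space of rulings.
- §4. $S$ is a plane or a quadric.
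- §5. Two inequalities from the flop.
- §6. The normal bundle $N_{S/X}$.
- §7. Singular points of $X^+$.
- §8. Examples.

The ground field is $\mathbb C$.

## §0. Introduction

**0.1. Problem.** *Classify the projective small resolutions of isolated Gorenstein singularities whose exceptional locus is irreducible.*

In dimension 3 the exceptional locus is a smooth rational curve. Reid [Re1] showed that the singularity is compound Du Val. Katz–Morrison [KaMo] divided the resolutions into six families, according to the generic multiplicity of the fiber, and Brown–Wemyss [BW] have recently classified them.

In dimension 4 the exceptional locus is a surface. For $K_X$-negative contractions of smooth 4-folds, such surfaces were determined by Kawamata [Kaw1] in the small case, and by Andreatta–Wiśniewski [AW] for isolated 2-dimensional fibers. Both arguments use the relatively ample and free linear system $|-K_X|$. A flopping contraction has no such system. A priori its exceptional surface may be non-normal or irrational, and its fiber may be non-reduced.

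The closest earlier result is the following.

**0.2. Theorem** (Wierzba–Wiśniewski [WW]). *A projective small contraction of a symplectic 4-fold is locally analytically the contraction of the zero section of $T^*\mathbb P^2$.*

No irreducibility is assumed there. Li–Li [LL] have extended this theorem to isolated symplectic singularities of every dimension at least 4. Without a symplectic form, D. Li [Li] and Kanemitsu [Kan] have classified, in low dimensions, the flops which are resolved by one smooth blow-up on each side. The flop of a smooth 4-fold may be singular (Matsuki [Mat]), and such flops cannot always be avoided (Fujino–Sato [FS]).

We assume nothing about 2-forms, about the singularities of the exceptional surface, or about the multiplicity of the fiber.

**0.3. Assumption A.** Let $\pi:X\to Y$ be a projective birational morphism from a smooth quasi-projective 4-fold to a normal variety, such that:

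(A-1) the exceptional locus is an irreducible surface $S$, and $\pi(S)$ is a point $y$;

(A-2) $K_X$ is numerically trivial on $S$.

We give $S$ its reduced structure. The singularity $(Y,y)$ is Gorenstein and terminal. We freely replace $Y$ by an affine étale neighborhood of $y$. Thus $K_X\sim0$, and by Artin approximation every line bundle on the analytic germ $(X,S)$ may be assumed algebraic.

Fix an ample divisor $L$ on $X$. The *flop* is
$$X^+=\operatorname{Proj}\bigoplus_{k\ge0}H^0(X,-kL)\longrightarrow Y,$$
which exists by [BCHM]. Let $S^+$ be its reduced fiber over $y$, and let $L^+$ be the transform of $-L$. Then $\dim S^+$ is 1 or 2.

**0.4. Main Theorem.** *Under Assumption A, suppose that $X^+$ is smooth or that $\dim S^+=1$. Then the analytic germ $(X,S)$ is one of the following.*

(M1) *$T^*\mathbb P^2$, along the zero section.*

(M2) *The total space of $\mathcal O_{\mathbb P^2}(-1)\oplus\mathcal O_{\mathbb P^2}(-2)$, along the zero section.*

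(M3) *A smooth hypersurface in the total space of $\mathcal O_{\mathbb P^3}(-1)^{\oplus2}$, along its intersection with the zero section. This intersection is a quadric of rank 3 or 4.*

**0.5. Corollary.** *If $X^+$ is smooth, then either $X\dashrightarrow X^+$ is a Mukai flop, or $(Y,y)$ is the cone over the Segre variety $(\mathbb P^1)^3$ and $X$, $X^+$ are two of its three small resolutions.*

The second flop is a family of Atiyah flops over $\mathbb P^1$. Both flops are known to induce derived equivalences ([BO], [Kaw4], [Na]).

The one remaining case is tied to the following conjecture.

**0.6. Conjecture** (Shokurov [Sh]). *A closed point of an $n$-fold with minimal log discrepancy at least $n$ is smooth.*

Landi [La] has proved that the minimal log discrepancy is at most $n$.

**0.7. Theorem.** *Under Assumption A, suppose that $X^+$ is singular and $\dim S^+=2$. Then Conjecture 0.6 fails for some isolated Gorenstein terminal 4-fold singularity.*

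Thus 0.4, 0.5 and 0.7 are unconditional. The statement that (M1)–(M3) exhaust *all* contractions satisfying Assumption A depends on this special case of Conjecture 0.6, which we do not prove. For reducible $S$ no comparable list exists (Example 8.2).

The proof runs as follows. In §1 we draw consequences from a vanishing theorem and from Mori's estimate for deformations of rational curves. In §2 we bound the conductor of $S$ by subadjunction, and show that the normalization is a plane, a $\mathbb P^1$-bundle or a cone. In §3 we study the deformation space of the rulings, which is a local complete intersection curve.

In §4 we show that either of two numerical inequalities forces $S$ to be a plane or a quadric. In §5 we obtain one of these inequalities from the flop. The Main Theorem is proved in §6, and Theorem 0.7 in §7.

## §1. $H^2(X,T_X)=0$ and its consequences

**Notation 1.0.** Let $\eta$ be the generic point of $S$, and put
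$$\gamma=\operatorname{ch}_2(T_X)\cdot S,\qquad q=S\cdot S,\qquad N=\mathcal Hom(I_S,\mathcal O_S).$$
Let $G=\operatorname{Aut}^0(S)$, and let $T^1$ be the space of first order deformations of the scheme $S$.

Since $Y$ is affine, the formal function theorem gives:

(1.0.1) A map of coherent sheaves on $X$ which is surjective at $\eta$ is surjective on $H^2$.

The aim of this section is the following.

**Theorem 1.1.**

(1) *$H^2(Z,\nu^*T_X)=0$ for every birational morphism $\nu:Z\to S$ from a projective variety.*

(2) *$S$ is Cohen–Macaulay and $H^1(\mathcal O_S)=H^2(\mathcal O_S)=0$. In particular $\operatorname{Pic}S=H^2(S,\mathbb Z)$.*

(3) *$H^0(N)=H^2(N)=0$, and $q=2-\chi(N)\ge2$.*

(4) *$\gamma+4\le\dim G-\dim T^1$.*

Vanishing in the top degree is also used to control singular fibers in [AW] and [WW].

**Definition 1.2.** A *boundary for $S$* is an effective $\mathbb Q$-divisor $\Gamma$ on $X$ with the following properties:

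- $-\Gamma$ is ample;
- over $\operatorname{Spec}\mathcal O_{X,\eta}$, the pair $(X,\Gamma)$ is log canonical and has exactly one divisor of log discrepancy $0$, whose center is $\eta$.

Such divisors exist. For $k\gg0$ the base locus of $|-kL|$ is $S$. Take any subsystem with base locus $S$, and let $c$ be the log canonical threshold of its base ideal at $\eta$. Start with $c$ times the average of many general members, and apply tie-breaking [Ko2, §8.7]. This gives:

(1.2.1) There is a boundary for $S$ whose class is arbitrarily close to $-ckL$.

**1.3. Proof of Theorem 1.1.**

(1) Let $w:W\to X$ be a log resolution of $S$ which is an isomorphism outside $S$, with exceptional divisor $E$. Steenbrink's theorem [St] says that $H^i(W,\Omega^j_W(\log E)(-E))=0$ for $i+j>4$.

Since $\dim S=2$, the pull-back of a 3-form restricts to zero on each component of $E$. So the split injection $\Omega^3_X\to Rw_*\Omega_W^3$ factors through $Rw_*\Omega^3_W(\log E)(-E)$. Hence $H^2(X,T_X)=H^2(X,\Omega_X^3)=0$. Now apply (1.0.1) to $T_X\to\nu_*\nu^*T_X$, and note that $R^1\nu_*\nu^*T_X$ has finite support.

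(2) Let $\Gamma$ be a boundary for $S$. Its multiplier ideal is contained in $I_S$ and equals $I_S$ at $\eta$. Nadel vanishing and (1.0.1) give $H^2(I_S)=0$. Since $H^i(\mathcal O_X)=0$ for $i>0$, we get $H^1(\mathcal O_S)=H^2(\mathcal O_S)=0$.

The quotient of the $S_2$-hull of $\mathcal O_S$ by $\mathcal O_S$ has finite length, and its sections inject into $H^1(\mathcal O_S)$. So this quotient is zero.

(3) The map $T_X\to N$ is surjective at $\eta$, so $H^2(N)=0$. We have $\mathcal Ext^1(\mathcal O_S,\mathcal O_S)=N$ and $\mathcal Ext^2(\mathcal O_S,\mathcal O_S)=\omega_S$, and the product $N\otimes N\to\omega_S$ is non-degenerate at $\eta$. A nonzero section of $N$ would therefore give a nonzero map $T_X|_S\to\omega_S$. By Serre duality this contradicts (1). Finally, Riemann–Roch gives
$$q=\chi(\mathcal O_S,\mathcal O_S)=\chi(\mathcal O_S)-\chi(N)+\chi(\omega_S)=2-\chi(N).$$

(4) Since $H^0(N)=0$, we have $H^0(T_X|_S)=H^0(T_S)=\operatorname{Lie}G$, and $T^1$ injects into $H^1(T_X|_S)$. Also $\chi(T_X|_S)=4+\gamma$. Now use (1). ∎

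**Lemma 1.4.** *Let $\varphi:\mathbb P^1\to S$ be birational onto its image. Then every component of $\operatorname{Hom}(\mathbb P^1,X)$ through $[\varphi]$ sweeps out $S$, and $\varphi$ lifts to the normalization of $S$.*

*Proof.* By Mori's estimate [Ko1, II.1.2], each such component has dimension at least $4>\dim\operatorname{Aut}\mathbb P^1$. All complete curves of $X$ lie in $S$. So there is a dominant map $T\times\mathbb P^1\to S$, where $T$ is a smooth curve and one member is $\varphi$. This map lifts to the normalization. ∎

## §2. The normalization of $S$

**Notation 2.0.** Let $\widetilde S$ be the normalization of $S$, let $\mu:S'\to\widetilde S$ be the minimal resolution, and let $\nu:S'\to S$ be the composite. Fix a boundary $\Gamma$ for $S$, and put $A=-\nu^*\Gamma$. This divisor is nef and big.

We use Sakai's vanishing theorem [Sa]. For a $\mathbb Q$-divisor $D$ on $S'$, it says that $H^i(K_{S'}+\lceil D\rceil)=0$ for $i>0$ if $D$ is nef and big, and that $R^1\mu_*\mathcal O(K_{S'}+\lceil D\rceil)=0$ if $D$ is $\mu$-nef.

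**Theorem 2.1.** *There are an effective $\mathbb Q$-divisor $\Delta$ and a nef $\mathbb Q$-divisor $\Lambda$ on $S'$ such that*
$$K_{S'}+\Delta+\Lambda\equiv-A\tag{2.1.1}$$
*and $\mathcal F:=\nu_*\mathcal O_{S'}(-\lfloor\Delta\rfloor)$ is an ideal of $\mathcal O_S$. Moreover $H^i(\mathcal F\otimes H)=0$ for $i>0$ and every nef line bundle $H$ on $S$.*

*Proof.* We follow Kawamata's proof of subadjunction [Kaw3]. On a log resolution $w:W\to X$, write
$$K_W+E+\Gamma_W=w^*(K_X+\Gamma),$$
where $E$ is the divisor of Definition 1.2. We may assume that $E\to S$ factors through $h:E\to S'$.

By local vanishing, the ideal $w_*\mathcal O_W(-\lfloor\Gamma_W\rfloor)\subset\mathcal O_X$ surjects onto $w_*\mathcal O_E(-\lfloor\Gamma_W\rfloor)$. The kernel is the multiplier ideal of $\Gamma$, and the first ideal is trivial at $\eta$. Hence:

(2.1.2) $w_*\mathcal O_E(-\lfloor\Gamma_W\rfloor)$ is a nonzero ideal of $\mathcal O_S$.

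In particular this sheaf has rank one, and the canonical bundle formula applies to $(E,\Gamma_W|_E)\to S'$ ([Kaw3], [Ko2, 8.3.7]). It gives (2.1.1). Here $\Delta$ is the discriminant. The divisor $\Lambda$ is the push-forward of a nef divisor from a higher model, so it is nef on the surface $S'$.

Let $Q\subset E$ be a prime divisor dominating a curve $P\subset S'$. Let $m$ be its multiplicity in $h^*P$, and let $a$ be its coefficient in $\Gamma_W|_E$. By the definition of the discriminant,
$$\operatorname{coeff}_P\Delta\ge\frac{a+m-1}{m},\qquad\text{so}\qquad m\lfloor\operatorname{coeff}_P\Delta\rfloor\ge\lfloor a\rfloor .$$
By (2.1.2), $\mathcal F\subset\mathcal O_S$ in codimension one. This holds everywhere because $S$ is $S_2$.

It follows that $\mu_*\Delta\ge0$. Since $-\Delta$ is $\mu$-nef, the negativity lemma gives $\Delta\ge0$. The vanishing follows from Sakai's theorem, since $-\lfloor\Delta\rfloor=K_{S'}+\lceil-K_{S'}-\Delta\rceil$. ∎

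Let $Z\subset S$ be the subscheme defined by $\mathcal F$. It contains the non-normal locus, which is empty or of pure dimension one. Every curve of $S'$ dominating a curve of $Z$ lies in $\lfloor\Delta\rfloor$.

**Corollary 2.2.**

(1) *$H^1(\mathcal O_Z)=0$. So the curves in $Z$ are smooth and rational, and two of them meet in at most one reduced point.*

(2) *Let $Z_1\subset Z$ be a reduced point or an integral curve, and let $H$ be a nef line bundle on $S$. Then $H^1(S,I_{Z_1}\otimes H)=0$.*

(3) *If $\lfloor\Delta\rfloor$ has only one component over a curve of $S$, and its multiplicity is one, then $S$ is normal at the generic point of that curve.*

*Proof.* (1) follows from $H^1(\mathcal O_S)=H^2(\mathcal F)=0$.

(2) By (1) we have $H^1(I_{Z_1/Z})=0$, and line bundles on $Z$ are determined by their degrees. So $H|_Z$ has a section with finitely many zeros, and hence $H^1(I_{Z_1/Z}\otimes H)=0$. Combine this with $H^1(\mathcal F\otimes H)=0$.

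(3) By (1) and Lemma 1.4, the component maps birationally onto the curve. So $\mathcal O_S/\mathcal F=\nu_*\mathcal O_{S'}/\mathcal F$ at the generic point of the curve. ∎

**Remark 2.3.** Let $H$ be a divisor on $S'$ of degree zero on every $\mu$-exceptional curve. Suppose that $H\cdot P=\deg(P\to\nu(P))$ for every curve $P$ dominating a curve of the non-normal locus. By the Mayer–Vietoris sequence and Theorem 1.1(2), $H$ is numerically the pull-back of a line bundle on $S$. We denote that line bundle by $H$ as well.

**Proposition 2.4.** *Either $S'\simeq\mathbb P^2$, or there is a $\mathbb P^1$-bundle $p:S'\to B$ whose fibers map birationally onto rational curves of minimal $L$-degree in $S$.*

*Proof.* By (2.1.1), $S'$ is uniruled. Let $d_0$ be the minimal $L$-degree of a rational curve in $S$. By Lemma 1.4, rational curves of degree $d_0$ cover $S'$. A general one, $l$, is free, so $-K_{S'}\cdot l\ge2$.

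Apply the cone theorem to the class of $l$. We find an extremal curve $l'$, which is a $(-1)$-curve, a fiber of a $\mathbb P^1$-bundle, or a line in $\mathbb P^2$, such that
$$\frac{-K_{S'}\cdot l'}{L\cdot l'}\ge\frac2{d_0}.$$
The resolution $\mu$ is minimal, so it contracts no $K_{S'}$-negative curve. Thus $L\cdot l'\ge d_0$. Hence $l'$ is a line, or a fiber of degree $d_0$. ∎

In the second case we write $f$ for a fiber and $b$ for the genus of $B$. Either $\mu$ is an isomorphism, or it contracts a section and $\widetilde S$ is a cone. By (2.1.1),
$$\lfloor\Delta\rfloor\cdot f\le1.\tag{2.4.1}$$

## §3. The space of rulings

**Notation 3.0.** In this section $p:S'\to B$ is either the bundle of Proposition 2.4 with $S'\not\simeq\mathbb P^1\times\mathbb P^1$, or one of the two rulings when $S=S'\simeq\mathbb P^1\times\mathbb P^1$.

Put $V=\nu^*T_X$. Let $M$ be the connected component of the space of genus zero stable maps to $X$ which contains the fibers of $p$, and put $C=M_{\rm red}$. Let $T^s$ be the saturation of $T_{S'}$ in $V$, and put $N^s=(V/T^s)^{\vee\vee}$.

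The divisor $K_{S'}-\det N^s$ is effective, so $N^s\subset N^{s\vee}\otimes\omega_{S'}\subset V^\vee\otimes\omega_{S'}$. Theorem 1.1(1) and Serre duality give
$$H^0(N^s)=0.\tag{3.0.1}$$

**Lemma 3.1.** *$M$ is a projective local complete intersection curve, $B\to C$ is birational, and the pull-back of $\omega_M$ to $B$ has degree $-\gamma$.*

*Proof.* We first show that $C$ is the image of $B$. This is clear if $S=\mathbb P^1\times\mathbb P^1$.

Otherwise every point of $M$ is a birational map from $\mathbb P^1$ onto its image, by minimality of the degree. By Lemma 1.4, every component of $M$ gives a covering family on $S'$. If $b>0$, all rational curves on $S'$ are fibers. If $b=0$, then $S'=\mathbb F_e$ with $e\ge1$, and its negative section $\sigma_0$ is not contracted when $e=1$. A moving curve which is not a fiber then has degree at least $L\cdot\sigma_0+eL\cdot f>L\cdot f$. This proves the claim.

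So $M$ is a projective scheme of dimension one, which is its expected dimension. It is therefore a local complete intersection, and its obstruction theory is its cotangent complex ([Ko1, II.1], [BF]). Hence $\omega_M^{-1}$ has degree $\deg Rp_*V-\deg p_*T_{S'/B}$ on $B$. By Grothendieck–Riemann–Roch this equals $\gamma$. ∎

**Lemma 3.2.** *Assume that $C\simeq\mathbb P^1$, and let $I$ be its ideal in $M$. Then*
$$\mathcal N:=\mathcal Hom(I/I^2,\mathcal O_C)=p_*V/p_*T_{S'}.$$
*If $\mathcal N$ has no summand of positive degree, then $\gamma\ge2$. Equality implies that $I/I^2$ is a trivial vector bundle, possibly zero.*

*Proof.* The formula for $\mathcal N$ follows from $\mathcal Hom(\Omega_M,\mathcal O_C)=p_*V/p_*T_{S'/B}$.

Under the hypothesis, $I/I^2$ is globally generated, and so is each $I^i/I^{i+1}$. A globally generated sheaf on $\mathbb P^1$ has $\chi\ge\operatorname{rank}$, with equality only if it is trivial. Hence $\chi(\mathcal O_M)\ge n$, where $n$ is the multiplicity of $M$. On the other hand, duality gives $2\chi(\mathcal O_M)=-\deg\omega_M=n\gamma$. ∎

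**Proposition 3.3.** *Assume that $\nu:S'\to X$ is an immersion at the general point of every curve dominating $B$.*

(1) *If $\gamma>0$, then $C\simeq\mathbb P^1$.*

(2) *If $C\simeq\mathbb P^1$, then $M=C$.*

*Proof.* Put $\mathrm{Ob}=R^1p_*V$. Let $r$ be its rank, $\tau$ the length of its torsion, and $\overline{\mathrm{Ob}}$ its torsion-free quotient. We have $H^1(\mathrm{Ob})=H^2(V)=0$, so $\chi(\overline{\mathrm{Ob}})\ge0$.

If $r=0$, then $M$ is generically smooth, hence reduced. Then $\gamma=2\chi(\mathcal O_M)$, and both statements follow. From now on assume that $r\ge1$.

**Claim.**
$$\gamma\le2-2b-2\chi(\overline{\mathrm{Ob}})-\tau.\tag{3.3.1}$$

By the assumption, $\det T^s=-K_{S'}+p^*R$ for an effective divisor $R$ on $B$. The sheaf $T^s/T_{S'/B}$ embeds in $p^*T_B(R)$. So
$$\chi(p_*T^s)\le6(1-b)+\deg R.$$
The sheaf $\Omega_{S'}\otimes\omega_{S'}$ has no sections on a fiber. Relative duality therefore gives
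$$\mathcal Hom(\mathrm{Ob},\omega_B)=p_*(V^\vee\otimes\omega_{S'})=(p_*N^s)(R).$$
Hence $p_*N^s$ has rank $r$ and Euler characteristic $-\chi(\overline{\mathrm{Ob}})-r\deg R$. It contains $p_*V/p_*T^s$, which has the same rank. Thus
$$4(1-b)+\gamma=\chi(p_*V)-\chi(\mathrm{Ob})\le6(1-b)+(1-r)\deg R-2\chi(\overline{\mathrm{Ob}})-\tau .$$
This proves the Claim.

If $C\simeq\mathbb P^1$, then $\mathcal N$ is a subsheaf of $p_*N^s$ of rank $r$. By (3.0.1) all its summands are negative. Lemma 3.2 gives $\gamma>2$, contrary to (3.3.1). This proves (2).

For (1), it remains by (3.3.1) to show that $\gamma\le0$ when $b=0$ and $C$ is singular. Factor $B\to C$ through a curve $C_1$ with a single node or cusp $x$. Let $U_1\to C_1$ be the family of stable maps induced from $M$, and let $\mathrm{Ob}_1$ be the first direct image of $T_X|_{U_1}$. The map $U_1\to S$ is birational, so $H^1(\mathrm{Ob}_1)=0$ by Theorem 1.1(1).

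The sheaf $\mathrm{Ob}$ is the pull-back of $\mathrm{Ob}_1$. So there is an exact sequence on $C_1$:
$$\mathrm{Ob}_1\longrightarrow\mathrm{Ob}\longrightarrow\mathrm{Ob}_1\otimes\mathbb C(x)\longrightarrow0.$$
Let $h$ be the dimension of the last term, and let $\tau_x$ be the length of the torsion of $\mathrm{Ob}$ over $x$. Discarding the torsion at the other points, we get $\chi(\overline{\mathrm{Ob}})+\tau_x\ge h$.

If $\tau_x=0$, then $\chi(\overline{\mathrm{Ob}})\ge r\ge1$. If $\tau_x>0$, then $h>r$, so $h\ge2$. In both cases (3.3.1) gives $\gamma\le0$. ∎

## §4. $S$ is a plane or a quadric

**Theorem 4.1.** *Assume one of the following:*

(a) *$\gamma>0$;*

(b) *some boundary for $S$ has $A^2>7.95$.*

*Then $S$ is isomorphic to $\mathbb P^2$, or to a quadric in $\mathbb P^3$ of rank 3 or 4.*

We show that every other surface allowed by §2 has both $\gamma\le0$ and $A^2\le640/81<7.95$. Several of these surfaces are among the non-normal del Pezzo surfaces of Reid [Re2]. Note that $G$ acts faithfully on $S'$. By Theorem 1.1(4), $\dim G\le4$ implies $\gamma\le0$.

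**Lemma 4.2.** *If $S$ is not normal and $S'$ is $\mathbb P^2$ or $\mathbb P^1\times\mathbb P^1$, then $\gamma\le0$ and $A^2\le2$.*

*Proof.* On $\mathbb P^1\times\mathbb P^1$, (2.1.1) and Corollary 2.2(3) show that $\lfloor\Delta\rfloor$ consists of one fiber of each ruling, and that the two fibers have the same image. So $\dim G\le4$ and $A^2\le2$.

On $\mathbb P^2$, they show that $\lfloor\Delta\rfloor$ is a pair of lines with the same image, or a double line $2l$. So $A^2\le1$. In the first case $\dim G\le4$.

In the second case $l$ maps birationally onto its image, by Lemma 1.4. Since $S$ is not normal, the generic stalk of $\mathcal O_S/\mathcal F$ is a coefficient field of that of $\mathcal O_{2l}$. It defines a $G$-invariant rational field of directions transversal to $l$. The stabilizer of $l$ has dimension 6, and its 2-dimensional subgroup of elations with axis $l$ acts freely on such fields. So $\dim G\le4$. ∎

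Next we treat cones.

**Lemma 4.3.** *Suppose that $S=\operatorname{Proj}R[x_0]$, where $R$ is a positively graded 2-dimensional Cohen–Macaulay domain and $\deg x_0=1$. If the embedding dimension $n$ of $R$ is 3 or 4, then $\dim T^1\ge n-2$.*

*Proof.* If $n=3$, add $\varepsilon x_0^d$ to the equation of $R$, where $d$ is its degree. This deformation is non-trivial.

If $n=4$, the ideal $J$ of $R$ is minimally generated by the maximal minors of a homogeneous $a\times(a+1)$ matrix (Hilbert–Burch). To each nonzero entry we may add a multiple of $\varepsilon x_0^d$, where $d$ is the degree of that entry. This gives a first order deformation of $S$.

If this deformation is trivial at the vertex, then the added constants are the derivatives of the entries along one tangent vector at the origin of $\mathbb C^4$. This follows from the uniqueness of minimal resolutions.

For $a=1$ the two entries have no linear terms, so $\dim T^1\ge2$.

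For $a\ge2$ every row has at least three nonzero entries. Indeed, a row is a relation among irreducible minimal generators. If it had only two nonzero entries, they would lie in $J$, and then a minimal generator would lie in $\mathfrak mJ$. Hence $\dim T^1\ge3a-4\ge2$. ∎

**Proposition 4.4.** *Suppose that $\mu$ contracts a section $\sigma$, and that $S$ is not a normal surface with $b=0$. Then $\gamma\le0$ and $A^2\le5$.*

*Proof.* Put $e=-\sigma^2$, $v=\nu(\sigma)$ and $H=\sigma+ef$. Write $A\equiv\kappa H$, so that $A^2=\kappa^2e$. We have $-K_{S'}\cdot H=e+2-2b$.

**Step 1.** $A^2\le5$.

Suppose first that $\sigma\subset\lfloor\Delta\rfloor$. By (2.4.1), $\lfloor\Delta\rfloor=\sigma+p^*\mathfrak d$ with $\mathfrak d$ effective, say of degree $k$. Intersecting (2.1.1) with $f$ and with $H$ gives
$$\kappa\le1,\qquad\kappa e\le e+2-2b-k.$$
Sakai's theorem gives $R^1\mu_*\mathcal O(-2\sigma-p^*\mathfrak d)=0$. So $\mathcal F_v$ surjects onto $H^0(\mathcal O_\sigma(-\sigma-p^*\mathfrak d))$. Elements of $\mathfrak m_v^2$ vanish twice along $\sigma$, and $\dim\mathfrak m_v/\mathfrak m_v^2\le4$. Hence $e-k+1-b\le4$. So $\kappa e\le5$, and $A^2\le5$.

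Suppose next that $\sigma\not\subset\lfloor\Delta\rfloor$. Intersecting (2.1.1) with $\sigma$ shows that $b=0$, and that $\lfloor\Delta\rfloor$ contains at most one fiber, counted with multiplicity. Since $S$ is then not normal, Corollary 2.2(3) shows that $\lfloor\Delta\rfloor$ has a horizontal component. This component has $H$-degree at least $e$. So $\kappa\le1$ and $\kappa e\le2$.

**Step 2.** We bound $\dim G$.

If a horizontal curve other than $\sigma$ lies over the non-normal locus, it is a section by (2.4.1). Then $G$ preserves two sections, so $\dim G\le1+3$, and we are done. We may therefore assume that the non-normal locus is a union of rulings, possibly empty. In either case $v\in Z$, since Step 1 shows that $\sigma\subset\lfloor\Delta\rfloor$ when $b>0$.

By Remark 2.3, $H$ comes from $S$. By Corollary 2.2(2) it has a section $x_0$ with $x_0(v)\ne0$. The divisor of $x_0$ is the zero section in an identification of $S'\setminus\sigma$ with a line bundle $\mathcal L$ of degree $e$ on $B$. Put
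$$U=H^0(S,\mathfrak m_v\otimes H)\subset H^0(B,\mathcal L).$$
Since $H\cdot f=1$, the map $x\mapsto x/x_0$ embeds $U$ in $\mathfrak m_v/\mathfrak m_v^2$. Let $n\le4$ be the dimension of the latter space.

The group $G$ preserves $|H|$, because $\operatorname{Pic}S$ is discrete. So the kernel of $G\to\operatorname{Aut}B$ lies in the group $\mathbb C^*\ltimes U$ of scalings of $\mathcal L$ and translations by $U$.

The image of $G$ in $\operatorname{Aut}B$ is finite if $b>0$, because it preserves $\mathcal L$. If $b=0$, we claim that the image has dimension at most one.

Otherwise it contains a subgroup $\mathbb G_a$. Its only fixed point $\infty$ corresponds to a ruling in the non-normal locus. By Corollary 2.2(2), applied to this ruling, $U$ has no base point at $\infty$. The only $\mathbb G_a$-invariant subspace with this property is $H^0(B,\mathcal L)$. But then $\mathfrak m_v$ generates the maximal ideal of the vertex of $\widetilde S$. So $S$ is normal at $v$, a contradiction.

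Therefore
$$\dim G\le2+\dim U\le2+n.\tag{4.4.1}$$

**Step 3.** $\gamma\le0$.

We may assume that $\dim G\ge5$. We claim that $G$ contains the scalings.

If $\dim U=3$, this follows from the dimension count in Step 2. If $\dim U=4$, the homogeneous functions $U/x_0$ generate $\mathfrak m_v$. So the Euler vector field preserves $\mathcal O_{S,v}$. Every curve of the non-normal locus passes through $v$, and $S$ is $S_2$. Hence the vector field preserves $\mathcal O_S$, and the claim follows.

Thus $R=\mathcal O(S\setminus\{x_0=0\})$ is graded, and $S=\operatorname{Proj}R[x_0]$. Lemma 4.3 and (4.4.1) give $\dim G-\dim T^1\le4$. Now apply Theorem 1.1(4). ∎

**Proposition 4.5.** *Suppose that $S$ is the cone over a rational normal curve of degree $e\ge2$. Then $e=2$ and $\gamma=2$. Moreover $h^0(N_{f/X})=2$ for every ruling $f$.*

*Proof.* The embedding dimension at the vertex is $e+1\le4$. We have $\dim G=e+5$, and $\dim T^1\ge e-1$ by Lemma 4.3. So $\gamma\le2$.

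Here $C\simeq\mathbb P^1$. Near $\sigma$ the map $\nu$ has the form $(s,u)\mapsto u(1,s,\dots,s^e)$. Hence
$$T^s/T_{S'}=T_\sigma\otimes\mathcal O_\sigma(\sigma)=\mathcal O_{\mathbb P^1}(2-e).$$
So $\mathcal N$ contains $\mathcal O(2-e)$, and by (3.0.1) the quotient has no sections.

Lemma 3.2 now shows that $\gamma=2$ and that $I/I^2$ is trivial. This forces $e=2$ and $I/I^2\simeq\mathcal O_C$. So every tangent space of $M$ has dimension 2. ∎

The last case is the following.

**Proposition 4.6.** *Suppose that $S$ is not normal, and that $\widetilde S=S'$ is a $\mathbb P^1$-bundle other than $\mathbb P^1\times\mathbb P^1$. Then $\gamma\le0$ and $A^2\le640/81$.*

*Proof.* If $\lfloor\Delta\rfloor$ were vertical, then $H^1(\mathcal F)=0$ would make it at most one reduced fiber, and $S$ would be normal. So by (2.4.1),
$$\lfloor\Delta\rfloor=\sigma+p^*\mathfrak d$$
for a section $\sigma$. Put $e=-\sigma^2$, $k=\deg\mathfrak d$, $\ell=\nu(\sigma)\simeq\mathbb P^1$, and $\delta=\deg(\sigma\to\ell)$.

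Since $\mathcal F\subset\mathcal O_S$, the map $\nu$ is an immersion at the general point of $\sigma$. So Proposition 3.3 applies.

**Claim 1.** *Suppose that $\delta=1$, and let $f$ be a fiber with $\nu(f)\neq\ell$. Then $S$ is normal at the generic point of $\nu(f)$.*

We may assume that $\nu(f)\subset Z$. By Corollary 2.2(1), $\nu(f)$ is smooth and meets $\ell$ in one reduced point. So no other fiber has the same image, and $d\nu$ is injective at $\sigma\cap f$. This proves Claim 1.

It follows that *some fiber $f_0$ maps onto $\ell$*. Otherwise $\delta=1$ by Lemma 1.4, and $S$ would be normal by Claim 1 and Corollary 2.2(3).

**Claim 2.** *$C\not\simeq\mathbb P^1$. Hence $\gamma\le0$.*

Otherwise $M=C\simeq B$ by Proposition 3.3(2). Then $h^0(N_{\ell/X})=1$, so $N_{\ell/X}\simeq\mathcal O\oplus\mathcal O(-1)^{\oplus2}$. The section given by moving $f_0$ would have no zeros. But it vanishes at $\sigma\cap f_0$, because both $\sigma$ and $f_0$ map into $\ell$. This proves the first statement, and Proposition 3.3(1) gives the second.

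**Claim 3.** *The embedding dimension of $S$ at a general point of $\ell$ is 4. Either $\delta=2$, or $\delta=1$ and $k\ge2$.*

Let $\mathcal R$ be the completed local ring of $S$ at the generic point of $\ell$. It embeds in the product of the completed local rings of $S'$ along $\sigma$ and along the fibers over $\ell$. Let $\mathcal R'$ be its image in the product of the latter factors.

Since $\mathcal F\subset\mathcal O_S$, the maximal ideal of $\mathcal R$ is $\mathfrak m_\sigma\times\mathfrak m_{\mathcal R'}$. Hence
$$3\ge\operatorname{edim}\mathcal R=\delta+\operatorname{edim}\mathcal R'.$$
If $\delta=1$ and $\mathcal R'$ is regular, then Claim 1 shows that $\mathbb P^1\simeq B\to M$ is a closed immersion. This contradicts Claim 2. So either $\delta=2$, or $\delta=1$ and $\mathcal R'$ is singular. This proves Claim 3.

Put $H=\sigma+(e+\delta)f$. By Remark 2.3 it comes from an ample line bundle on $S$, which has degree one on $\ell$.

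**Claim 4.** $e+\delta-k+1-b\le8$.

Let $J$ be the ideal of $\ell$ in $S$. By Claim 3, the surjection $N_{\ell/X}^\vee\to J/J^2$ is an isomorphism. This bundle has rank 3 and degree 2, so $\chi(J/J^2\otimes H)=8$.

The line bundle $\mathcal F^2\otimes H$ on $S'$ has degree $-1$ on the fibers. So it has no cohomology, and $H^2(J^2\otimes H)=0$ by (1.0.1). With Corollary 2.2(2) this gives $H^1(J/J^2\otimes H)=0$.

Also $H^0(J^2\otimes H)=0$, since $H\cdot f=1$. Hence $h^0(\mathcal F\otimes H)\le h^0(J\otimes H)\le8$. Riemann–Roch on $B$ gives Claim 4.

We can now bound $A^2$. Since $A\cdot\sigma=\delta A\cdot f$, we have $A\equiv\kappa H$, with $\kappa\le1$. So $A^2=\kappa^2(e+2\delta)$. If $e<0$, then $A^2<4$.

If $e\ge0$, intersect (2.1.1) with the nef divisor $\sigma+ef$. This gives
$$\kappa(e+\delta)\le t:=e+2-2b-k.$$

For $\delta=1$, Claims 3 and 4 give $t\le\min(8,e)$. So
$$A^2\le\frac{t^2(e+2)}{(e+1)^2}\le\frac{640}{81}.$$
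For $\delta=2$, Claim 4 and $k\geq1$ give $t\le\min(7,e+1)$. So
$$A^2\le\frac{t^2(e+4)}{(e+2)^2}\le\frac{490}{64}<\frac{640}{81}.\qquad∎$$

**4.7. Proof of Theorem 4.1.** By Proposition 2.4 and 4.2–4.6, $S$ is a plane, a quadric cone or a $\mathbb P^1$-bundle. In the last case $b=0$ by Theorem 1.1(2), and there is no negative section by Lemma 1.4. So $S\simeq\mathbb P^1\times\mathbb P^1$. ∎

## §5. Two inequalities from the flop

**Theorem 5.1.**

(1) *If $\dim S^+=1$, then condition 4.1(b) holds.*

(2) *If $X^+$ is smooth, then $X^+\to Y$ satisfies Assumption A, and condition 4.1(a) holds for both $X$ and $X^+$.*

Log discrepancies are the same on $X$, $Y$ and $X^+$. Since $X$ is smooth and $S$ is irreducible:

(5.1.1) Exactly one divisor with center $y$ has log discrepancy 2, namely the one obtained by blowing up $S$. All the others have log discrepancy at least 3.

**5.2. Proof of Theorem 5.1(1).** Choose $k$ such that $kL^+$ is Cartier and free. Two general sections have no common zero on the curve $S^+$. After shrinking $Y$, they have no common zero on $X^+$.

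As sections of $-kL$ on $X$, they cut out a cycle $mS$. Intersecting with $S$ gives
$$k^2L^2\cdot S=mq.$$
Let $c$ be the log canonical threshold at $\eta$ of the ideal which they generate.

An ideal primary to the maximal ideal of a 2-dimensional regular local ring, with multiplicity $m$ and threshold $c$, satisfies $c^2m\ge4$. This is Corti's inequality; see [dFEM]. By Theorem 1.1(3),
$$(ckL)^2\cdot S=c^2mq\ge4q\ge8.$$
Now apply (1.2.1). ∎

**5.3. Proof of Theorem 5.1(2).** Every component of $S^+$ is covered by rational curves [Kaw2], and these move by Mori's estimate. So every component is a surface. By (5.1.1), $S^+$ is irreducible. Thus Assumption A holds for $X^+$, and $q^+=S^+\cdot S^+>0$.

For the rest of this proof we compactify $Y$ so that $y$ is its only singular point. Then $X$ and $X^+$ are smooth projective varieties, with the common open set $U=Y\setminus\{y\}$. Let $\alpha:W\to X$ and $\beta:W\to X^+$ be a common resolution which is an isomorphism over $U$. Put
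$$t=\frac{\alpha^*[S]\cdot\beta^*[S^+]}{\sqrt{qq^+}}.$$

Consider classes $a\in H^4(X,\mathbb Q)$ and $a^+\in H^4(X^+,\mathbb Q)$ which agree on $U$. Put
$$x=\frac{a\cdot S}{\sqrt q},\qquad x^+=\frac{a^+\cdot S^+}{\sqrt{q^+}}.$$
The orthogonal complement of $[S]$ is the image of $H^4_c(U)$, and likewise for $[S^+]$. Decomposing $a$ and $a^+$ accordingly, we get
$$a^2-(a^+)^2=x^2-(x^+)^2.\tag{5.3.1}$$

Let $R\subset X^+$ be a general complete intersection surface of very ample divisors. It meets $S^+$ in $n>0$ points. Then $R'=\beta^{-1}(R)$ is a smooth surface, and $\rho:R'\to R$ is an isomorphism outside these points. The class $[R]-(n/q^+)[S^+]$ comes from $H_c^4(U)$. Hence
$$a^+\cdot R-\alpha^*a\cdot R'=\frac n{\sqrt{q^+}}\,(x^+-tx).\tag{5.3.2}$$

**Step 1.** $t<1$.

Take $a=L^2$ and $a^+=(L^+)^2$. The divisor $D=(\alpha^*L+\beta^*L^+)|_{R'}$ is $\rho$-exceptional.

It is not zero. Indeed, over a neighborhood of $y$, a multiple of $L$ is generated by its sections. Regarded as sections of a multiple of $-L^+$, all of these vanish on $S^+$.

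So the left side of (5.3.2) equals $-D^2>0$, and $x^+>tx$. By symmetry, $x>tx^+$. Since $x$ and $x^+$ are positive, $t<1$.

**Step 2.** *For $a=\operatorname{ch}_2(T_X)$ and $a^+=\operatorname{ch}_2(T_{X^+})$, we have $x^+>tx$ and $x>tx^+$.*

Put $\mathcal E=\alpha^*T_X|_{R'}$ and $\mathcal E^+=T_{X^+}|_R$. Then $(\rho_*\mathcal E)^{\vee\vee}=\mathcal E^+$ and $\det\mathcal E=\rho^*\det\mathcal E^+$. By Riemann–Roch, the left side of (5.3.2) is
$$\chi(\mathcal E^+)-\chi(\mathcal E)=\operatorname{length}(\mathcal E^+/\rho_*\mathcal E)+\operatorname{length}R^1\rho_*\mathcal E .$$
This is the local second Chern class of Wahl [Wa].

If it were zero, the map $\rho^*\mathcal E^+\to\mathcal E$ would be an isomorphism, because its determinant is one. But since $D\ne0$, some $\rho$-exceptional rational curve is not contracted by $\alpha$. On that curve $\mathcal E$ contains $T_{\mathbb P^1}=\mathcal O(2)$, so $\mathcal E$ is not trivial there. This contradiction proves the first inequality, and the second follows by symmetry.

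**Step 3.** *For the classes of Step 2, $x^2=(x^+)^2$.*

The varieties $X$ and $X^+$ have the same $\chi(\mathcal O)$. They have the same signature, because $q$ and $q^+$ are both positive. Their Chern numbers involving $c_1$ agree, because $K_Y$ is represented by a divisor missing $y$.

Modulo these Chern numbers, $720\chi(\mathcal O)$ equals $3c_2^2-c_4$, and 45 times the signature equals $3c_2^2+14c_4$. So $c_2^2$ agrees as well. Now use (5.3.1).

Finally, adding the two inequalities of Step 2 gives $(1-t)(x+x^+)>0$. By Steps 1 and 3, $x=x^+>0$. ∎

## §6. The normal bundle $N_{S/X}$

In this section we assume the hypothesis of the Main Theorem. By Theorems 4.1 and 5.1, $S$ is a plane or a normal quadric.

Since $H^i(\mathcal O_X)=0$ for $i>0$, the Picard group of the germ $(X,S)$ is $H^2(S,\mathbb Z)$. So $\mathcal O_S(1)$ extends to a line bundle $\mathcal O_X(1)$.

**Proposition 6.1.** *If $S$ is a quadric, then $N\simeq\mathcal O_S(-1)^{\oplus2}$, and $(X,S)$ is of type (M3).*

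*Proof.* We have $\det N=\omega_S=\mathcal O_S(-2)$.

Suppose that $S$ is smooth. Proposition 3.3(2), applied to both rulings, gives $H^0(N|_f)=0$ for every line $f$. So $N(1)$ is trivial on all lines, and hence trivial.

Suppose that $S$ is a cone with vertex $v$. Let $N_0$ be the image of $T_vX$ in the fiber $N(v)$; it is a line. For each ruling $f$ there is an exact sequence
$$0\to\mathcal O_f(1)\to N_{f/X}\to N|_f\to N(v)/N_0\to0 .$$
By Proposition 4.5, the map $H^0(N|_f)\to N(v)/N_0$ is injective.

If $H^0(N|_f)\ne0$ for all $f$, this map trivializes the line bundle $p_*\nu^*N$. That contradicts $H^0(N)=0$. So $N(1)$ is trivial on a general ruling. It follows that a section of $N(1)$ vanishing at $v$ is zero.

On the other hand,
$$4+\gamma=\chi(T_X|_S)=\chi(T_{\mathbb P^3}|_S)-\chi(\mathcal O_S(2))+\chi(N)=6+\chi(N).$$
Since $\gamma=2$, we get $\chi(N)=0$ and $\chi(N(1))=2$. Also $H^2(N(1))=0$. So $N(1)$ has two sections which are independent at $v$. Their determinant is a nonzero constant, and $N(1)$ is trivial.

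In both cases $I_S^k/I_S^{k+1}$ is a sum of copies of $\mathcal O_S(k)$, and $H^1(\mathcal O_S(j))=0$ for all $j$. So the coordinates of $\mathbb P^3$ lift to sections $x_0,\dots,x_3$ of $\mathcal O_X(1)$. Likewise, a basis of $H^0(N^\vee(-1))$ lifts to sections $y_1,y_2$ which generate $I_S(-1)$ near $S$.

These sections embed a neighborhood of $S$ in the total space of $\mathcal O_{\mathbb P^3}(-1)^{\oplus2}$. The preimage of the zero section is $S$. ∎

**Remark 6.2.** The pencil $(y_1:y_2)$ contracts the exceptional divisor $S\times\mathbb P^1$ of the blow-up of $S$ onto $\mathbb P^1$. So the flop with respect to $\mathcal O_X(1)$ has a one-dimensional exceptional locus. If $S$ is a quadric cone, this is the only flop.

**Proposition 6.3.** *If $S\simeq\mathbb P^2$, then $N\simeq\Omega_{\mathbb P^2}$ or $N\simeq\mathcal O(-1)\oplus\mathcal O(-2)$.*

*Proof.* Since $c_1(N)=-3$ and $H^0(N)=0$, every subsheaf of $N$ has negative slope. Hence
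$$H^0\big((\operatorname{Sym}^kN)(-1)\big)=0\qquad(k\ge0).\tag{6.3.1}$$

**Claim.** $H^1(X,\mathcal O_X(-2))=0$.

Let $\mathcal G$ be the divisorial sheaf on $X^+$ corresponding to $\mathcal O_X(-2)$. It is $\mathbb Q$-Cartier and ample, so $H^1(X^+,\mathcal G)=0$. There are therefore injections
$$H^1(X,\mathcal O_X(-2))\hookrightarrow H^1(X\setminus S,\mathcal O_X(-2))\hookrightarrow H^2_{S^+}(X^+,\mathcal G).$$

If $\dim S^+=1$, the last group is zero, because $\mathcal G$ is Cohen–Macaulay [KM, 5.25].

If $X^+$ is smooth, then $S^+$ is also a plane or a normal quadric. The two germs have the same Picard group $\mathbb Z$, which excludes the smooth quadric. Remark 6.2, applied to $X^+$, excludes the cone. So $S^+\simeq\mathbb P^2$ and $\mathcal G|_{S^+}=\mathcal O(2)$.

The sheaf $\mathcal H^2_{S^+}(\mathcal G)$ is then filtered by the bundles $(\operatorname{Sym}^kN_{S^+/X^+})(-1)$. These have no sections, by (6.3.1) for $X^+$. This proves the Claim.

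By (6.3.1), Serre duality and the formal function theorem, $H^2(I_S^2(-2))=0$. The Claim gives $H^1(I_S(-2))=0$. Hence $H^1(N^\vee(-2))=0$. Also $H^2(N^\vee(-3))=H^0(N)^\vee=0$.

So $N^\vee(-1)$ is $0$-regular, and hence globally generated. It has degree one, so it splits as $\mathcal O\oplus\mathcal O(1)$ on every line. By Van de Ven [V], it is $\mathcal O\oplus\mathcal O(1)$ or $T_{\mathbb P^2}(-1)$. ∎

**6.4. Proof of the Main Theorem and of Corollary 0.5.** We use Grauert's criterion [Gr]. Let $S$ be smooth with $N^\vee$ ample, and suppose that
$$H^1(T_S\otimes\operatorname{Sym}^kN^\vee)=H^1(N\otimes\operatorname{Sym}^{k+1}N^\vee)=0\qquad(k\ge1).$$
Then $(X,S)$ is isomorphic to the germ of the zero section of $N$.

By Bott's theorem these conditions hold for both bundles of Proposition 6.3. This gives (M1) and (M2). Together with Proposition 6.1, it proves the Main Theorem.

Suppose that $X^+$ is smooth. Then $S^+$ is a surface, by Theorem 5.1(2). This excludes the quadric cone, by Remark 6.2. It also excludes (M2), whose flop is toric with exceptional locus $\mathbb P(1,2)$. In case (M1) the only flop is the Mukai flop.

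For the smooth quadric, Grauert's criterion applies again. So $X$ is locally the total space of $\mathcal O(-1,-1)^{\oplus2}$, and $Y$ is the cone over $(\mathbb P^1)^3$. This toric singularity has three projective small resolutions, one for each factor. ∎

## §7. Singular points of $X^+$

In this section we prove Theorem 0.7.

**Notation 7.0.** Let $P$ be an isolated Gorenstein terminal 4-fold singularity. Take a log resolution which is an isomorphism outside $P$. Let $D=\bigcup D_j$ be its exceptional divisor, and let $a_j$ be the log discrepancy of $D_j$.

The contribution of $P$ to Batyrev's stringy $E$-function [Ba] is
$$E_{\rm st}(P)=\sum_{J\ne\emptyset}E(D_J^\circ;u,v)\prod_{j\in J}\frac{uv-1}{(uv)^{a_j}-1}.$$
Here $D_J^\circ$ are the open strata of $D$, and $E$ is the Hodge–Deligne polynomial. The stringy $E$-function is invariant under proper crepant birational maps.

**Lemma 7.1.** *Let $P_1,\dots,P_r$ be analytically $\mathbb Q$-factorial singularities of this kind, with minimal log discrepancy at least 3. If $\sum E_{\rm st}(P_i)$ is a polynomial, then every $P_i$ has minimal log discrepancy at least 4.*

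*Proof.* We compute the coefficient of $uv$ in this polynomial in two ways.

First expand in powers of $(uv)^{-1}$. The term indexed by $J$ has total degree $2(4-\sum_{j\in J}a_j)\le2$. So the coefficient of $uv$ is the total number of divisors $D_j$ with $a_j=3$.

Next expand at $u=v=0$. Each factor is $1-uv+O((uv)^2)$. So the coefficient of $uv$ in $E_{\rm st}(P)$ equals that in $E(D)$, minus the number of components of $D$.

The group $H^k(D)$ has weights at most $k$, and it is pure for $k\ge4$ [PS, Ch. 6]. So the coefficient of $uv$ in $E(D)$ is at most $b_2(D)$. Since $P$ is rational and analytically $\mathbb Q$-factorial, $b_2(D)$ equals the number of components of $D$. Thus the coefficient of $uv$ in $E_{\rm st}(P)$ is at most zero.

Comparing the two computations, no $a_j$ equals 3. ∎

**7.2. Proof of Theorem 0.7.** The variety $X^+$ is terminal, so it is smooth at the generic point of a surface in $S^+$. Blowing up this surface gives the divisor of (5.1.1). So no divisor of log discrepancy 2 has its center in $\operatorname{Sing}X^+$.

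Along a curve of singularities, a general transversal section would be a terminal Gorenstein 3-fold singularity. This has a divisor of log discrepancy 2 [Mar]. Therefore $\operatorname{Sing}X^+$ is a finite set, and it is non-empty by assumption. Each of its points has minimal log discrepancy at least 3.

The stringy $E$-function of $X^+$ equals $E(X)$. Hence $\sum_{P\in\operatorname{Sing}X^+}E_{\rm st}(P)$ is a polynomial.

Suppose that some $P$ is not analytically $\mathbb Q$-factorial. Then an étale neighborhood of $P$ has a non-trivial projective small modification [BCHM]. No divisor over $P$ has log discrepancy 2. So the modification has isolated singularities, and its exceptional locus is a union of rational curves. These curves do not move, so by Mori's estimate the modification is singular.

Replace $P$ by the singular points of this modification. Our set of points stays non-empty, and the sum stays a polynomial. The number of divisors of log discrepancy 3 centered at these points is finite. It drops at this step, because the blow-up of an exceptional curve is no longer counted.

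After finitely many steps Lemma 7.1 applies. It gives a singular point with minimal log discrepancy at least 4. ∎

## §8. Examples

**Example 8.1.** The quadric cone occurs in (M3). Let $\mathbb C^*$ act on $\mathbb C^6$ with weight $1$ on $x_0,\dots,x_3$ and weight $-1$ on $y_1,y_2$. The hypersurface
$$x_0x_1+x_2^2+y_1x_3^3=0$$
is smooth where $x\ne0$. Let $X$ be the quotient of this open set, and let $Y$ be the affine quotient. Then $X\to Y$ satisfies Assumption A, with $S=\{x_0x_1+x_2^2=0\}\subset\mathbb P^3$.

**Example 8.2.** Without irreducibility, every Dynkin diagram of type A, D or E occurs.

Take a Du Val singularity, graded so that its 2-form has weight 1. Pull back its semi-universal deformation to a line through a regular element of the Cartan subalgebra. The total space $\mathcal Y$ is a quasi-homogeneous isolated 3-fold singularity, whose volume form has weight 2. It has an equivariant projective small resolution $\mathcal X$, whose exceptional curves form the Dynkin configuration [Sl].

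Let $\mathbb C^*$ act on $\mathbb C^2$ with weights $(-1,-1)$, and put
$$X=\big(\mathcal X\times(\mathbb C^2\setminus0)\big)/\mathbb C^*\longrightarrow Y=(\mathcal Y\times\mathbb C^2)/\!\!/\mathbb C^*.$$
The action defining $X$ is free and preserves a volume form. So $X$ is a smooth 4-fold with $K_X\sim0$.

The morphism is an isomorphism outside the vertex of $Y$. The fiber over the vertex is a bundle over $\mathbb P^1$ whose fiber is the fundamental cycle of the Du Val singularity.

So there can be arbitrarily many exceptional surfaces, and for $E_8$ one of them has multiplicity 6. Type $A_1$ gives the cone over $(\mathbb P^1)^3$.
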